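# Landau–Ginzburg branes: the open-closed field theory and exponential lower bounds on rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every non-compact Kähler Calabi–Yau manifold with a holomorphic function whose critical set is compact defines an open-closed topological field theory. This settles the existence conjecture of Babalic, Doryn, Lazaroiu and Tavakol, with a necessary Todd correction in the bulk-boundary map. We then prove exponential lower bounds towards the Buchweitz–Greuel–Schreyer conjecture on the size of matrix factorizations. On smooth hypersurfaces of fixed degree, they hold for all non-split ACM bundles in positive characteristic and for all semistable ones over ℂ. For complex Ulrich bundles the bound is independent of the degree.

## 1. Introduction

Babalic, Doryn, Lazaroiu and Tavakol [BDLT2] identify the B-type branes of a Stein Landau–Ginzburg model with projective factorizations over the ring of holomorphic functions. We address two basic questions about branes. Do they form a field theory for a general target? And how small can they be?

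### 1.1 The field theory

Let $X$ be a connected non-compact Kähler manifold of dimension $d$ with a holomorphic volume form $\Omega$. Let $W$ be a holomorphic function with compact critical set. A *brane* $a=(E,D)$ is a holomorphic superbundle with an odd holomorphic endomorphism satisfying $D^2=W$. Branes form the twisted Dolbeault category $\mathrm{HDF}(X,W)$. The bulk algebra $\mathrm{HPV}(X,W)$ is the twisted Dolbeault cohomology of polyvector fields, with the wedge product.

An open-closed topological field theory on these spaces amounts to the following data [BDLT1, §2].

* **(T1)** Non-degenerate supersymmetric traces $\mathrm{Tr}$ on $\mathrm{HPV}$ and $\mathrm{tr}_a$ on $\mathrm{HDF}$.
* **(T2)** Unital algebra maps $e_a:\mathrm{HPV}\to\mathrm{End}(a)$ that supercommute with all morphisms.
* **(T3)** The *Cardy constraint*. Define $f_a$ by $\mathrm{Tr}(hf_a(\alpha))=\mathrm{tr}_a(e_a(h)\alpha)$. With the Koszul signs written out, the constraint is
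$$(-1)^{d|\alpha|}\,\mathrm{Tr}\big(f_a(\alpha)f_b(\beta)\big)=\operatorname{str}_{\mathrm{Hom}(a,b)}\big(t\mapsto(-1)^{|\alpha|(|\beta|+|t|)}\beta t\alpha\big).$$

The existence of this theory was conjectured in [BDLT1], and Doryn and Lazaroiu [DL] proved (T1). The Cardy constraint is known for isolated singularities [PV] and for algebraic pairs [Ki]. For $W=0$, the role of the square root of the Todd class is known from [Ko, Ca, CV].

**Theorem A.** *For every such pair $(X,W)$, the traces (2) and the maps (1) below satisfy (T1)–(T3).*

Here $X$ need not be Stein or algebraic, and the critical set may have any dimension. The maps (1) contain a factor $\hat A(X)^{1/2}$. Remark 4.1 shows that the theorem is false without it.

### 1.2 The size of a brane

Let $V\subset\mathbb P^{n+1}$ be a smooth hypersurface of dimension $n\ge1$ and degree $m\ge2$ over an algebraically closed field $k$. Graded matrix factorizations of its equation correspond to *ACM bundles*, those with no intermediate cohomology in any twist [Ei]. Such a bundle is *split* if it is a sum of bundles $\mathcal O(i)$. It is *Ulrich* if it has a linear presentation. Buchweitz, Greuel and Schreyer [BGS] conjectured in 1987 that a non-split ACM bundle has rank at least $2^{\lfloor(n-1)/2\rfloor}$.

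For general ACM bundles there are results in small rank (see [Tr]), and Erman [Er] treated generic polynomials. To my knowledge, no superlinear bound on all smooth hypersurfaces was known in any degree $m\ge3$.

For complex Ulrich bundles, Lopez, Raychaudhury and Takahashi [LRT] improved the bound $\sqrt{n+2}-1$ of [BES] to roughly $n$. Dhillon, Ramanathan and Visscher [DRV] proved that the rank is divisible by $\prod_{p\mid m}p^{\lfloor s/(p-1)\rfloor}$, where $s=\lfloor (n-1)/2\rfloor$. This gives the conjecture for Ulrich bundles in even degree, but the divisor is $1$ when all prime factors of $m$ exceed $(n+1)/2$. So the best bound valid in all degrees was linear.

**Theorem B.** *Let $\mathcal M$ be a non-split ACM bundle of rank $a$ on $V$.*

1. *If $\operatorname{char}k=p>0$, then $a\ge\frac1{2m}\exp\frac{n}{3pm}$.*
2. *If $k=\mathbb C$ and $\mathcal M$ is slope-semistable, then $a\ge\frac1{2m}\exp\frac{2n}{9m}$.*
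3. *If $k=\mathbb C$ and $\mathcal M$ is Ulrich, then $a\ge\frac1{105}\exp\frac n{23}$, whatever the degree.*

There is also a local version without homogeneity. The rank of a factorization always means its total rank.

**Theorem C.** *Let $W$ be a non-unit of $S=k[[x_1,\dots,x_d]]$. Suppose that $(W,\partial_1W,\dots,\partial_dW)$ contains a parameter ideal of colength $\mu$, and put $\nu=\mu^{1/d}$. Let $E,F$ be matrix factorizations of $W$.*

1. *If $\operatorname{char}k=p>0$ and $E$ is not contractible, then $\operatorname{rk}E\ge\exp\frac d{3p\nu}$.*
2. *If $k=\mathbb C$ and the Euler characteristic $\chi(E,F)$ is non-zero, then $\operatorname{rk}E\cdot\operatorname{rk}F\ge\exp\frac d{3\nu}$.*

Part 2 applies at each isolated critical point of the models of [BDLT2], with $\mu$ the Milnor number.

These results do not prove the full Buchweitz–Greuel–Schreyer conjecture. The bases are smaller than $\sqrt2$, and general unstable bundles in characteristic zero remain open.

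Sections 2–5 prove Theorem A. They use Getzler's rescaling and Kapranov's idea [Ka] that the Atiyah class is a Lie bracket. Sections 6–9 prove Theorems B and C and can be read independently. They build on the tensor power methods of Walker [Wa], Brown–Miller–Thompson–Walker [BMTW] and VandeBogert [Va].

## 2. The traces and the bulk-boundary maps

All brackets are supercommutators. Put $\mathcal A=\Omega^{0,*}(X)$.

For a brane $(E,D)$, let $Q=\bar\partial+D$, so that $Q^2=W$. Choose a Hermitian metric making the even and odd parts orthogonal. Let $\nabla$ be the $(1,0)$-part of the Chern connection and $F_E$ the Chern curvature. Define the even element
$$\mathrm{At}_E=[\nabla,Q]=F_E+\nabla D\in\Omega^{1,*}(\operatorname{End}E).$$
Then $[Q,\mathrm{At}_E]=[W,\nabla]=-dW$, and hence $[Q,e^{-\mathrm{At}_E}]=dW\wedge e^{-\mathrm{At}_E}$.

Let $R$ be the curvature of $TX$, and put
$$\mathrm{td}=\det\frac R{e^R-1},\qquad \hat A=\det\frac{R/2}{\sinh(R/2)}.$$
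Since $K_X$ is trivial, $\operatorname{tr}R$ is $\bar\partial$-exact. So $\mathrm{td}-\hat A$ is $\bar\partial$-exact.

Let $\psi_i$ denote contraction with $\partial/\partial z^i$. The algebra $\mathrm{PV}=\mathcal A(\wedge TX)$, locally $\mathcal A[\psi_1,\dots,\psi_d]$, acts on forms. We write this action as $h\cdot u$. The differential of $\mathrm{PV}$ is $[\bar\partial-dW\wedge,\ \cdot\ ]$, so $\psi_i\mapsto-\partial_iW$. This is the convention of [BDLT1] after rescaling $\psi$.

Let $\pi$ be the projection of forms onto holomorphic degree zero. Define
$$e_a(h)=\pi\big(h\cdot(\hat A^{1/2}e^{-\mathrm{At}_E})\big).\tag1$$
This is a chain map, because $[Q,\cdot]-dW\wedge$ kills $\hat A^{1/2}e^{-\mathrm{At}_E}$ and $\pi$ kills multiples of $dW$. For compactly supported cochains, put
$$\mathrm{Tr}(h)=(2\pi i)^d\int_X\Omega\wedge\pi(h\cdot\Omega),\qquad \mathrm{tr}_a(\alpha)=\int_X\Omega\wedge\operatorname{str}\alpha.\tag2$$

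We use the following results of [BDLT1, DL]. The complexes $\mathrm{PV}$ and $\mathcal A(\operatorname{Hom}(E,F))$ have finite-dimensional cohomology, which compactly supported cochains also compute. The traces (2), which are theirs up to constants, induce non-degenerate supersymmetric pairings. This is (T1).

## 3. A Lefschetz formula

**Proposition 3.1.** *Let $(G,D)$ be a holomorphic factorization of $0$ on $X$ such that $H=H(\mathcal A(G),Q)$ is finite-dimensional. For every closed, even, compactly supported $\gamma\in\mathcal A(\operatorname{End}G)$,*
$$\operatorname{str}(\gamma\mid H)=(2\pi i)^{-d}\int_X\mathrm{td}\wedge\operatorname{str}(\gamma e^{-\mathrm{At}_G}).$$

*Proof.* **Step 1.** Let $K$ be an even operator on $\mathcal A(G)$ that commutes with $Q$ and has a smooth compactly supported kernel. We claim that
$$\operatorname{str}(K\mid H)=\int_X\operatorname{str}K(x,x).$$

The operator $K$ is compact on the Fréchet space $\mathcal A(G)$. For $\lambda\ne0$ and large $N$, Riesz theory gives a decomposition of complexes
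$$\mathcal A(G)=V_\lambda\oplus\operatorname{im}(K-\lambda)^N,\qquad V_\lambda=\ker(K-\lambda)^N.$$
Here $V_\lambda$ is finite-dimensional, and $K-\lambda$ is invertible on the second summand. So $H(V_\lambda)$ is the generalized $\lambda$-eigenspace of $K$ on $H$.

The $V_\lambda$ are also the generalized eigenspaces of the trace class operator $K$ on $L^2$. By Lidskii's theorem, the integral equals $\sum\lambda\operatorname{sdim}V_\lambda=\sum\lambda\operatorname{sdim}H(V_\lambda)$. This proves the claim.

**Step 2.** Put $\Delta=[Q,\bar\partial^*]$. It differs from the Dolbeault Laplacian $\Box$ by a bundle endomorphism. Choose a relatively compact open set $U\supset\operatorname{supp}\gamma$, and $\phi\in C_c^\infty(U)$ equal to $1$ near $\operatorname{supp}\gamma$. Embed a neighbourhood of $\bar U$ in a closed manifold by doubling. Extend the bundle and $Q$ to it, and extend $\Delta$ as an operator of Laplace type.

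Set $I_t=\int_0^te^{-s\Delta}ds$ and
$$K_t=\gamma-[Q,\gamma\,\bar\partial^*I_t\,\phi]=\gamma e^{-t\Delta}\phi+\gamma\,\bar\partial^*\big([Q,I_t]\phi+I_t[Q,\phi]\big).$$
This is an operator on $X$. It commutes with $Q$ and induces $\gamma$ on $H$.

The operator $[Q,\phi]$ is supported away from $\operatorname{supp}\gamma$. Duhamel's formula expresses $[Q,I_t]$ through $[Q,\Delta]$, which is supported outside $U$. The last term of $K_t$ therefore involves only heat kernels away from the diagonal, so its kernel is smooth, compactly supported and $O(t^\infty)$. Step 1 gives
$$\operatorname{str}(\gamma\mid H)=\lim_{t\to0}\int_X\operatorname{str}\big(\gamma(x)e^{-t\Delta}(x,x)\big).$$

**Step 3.** Write $e^{-t\Delta}(x,x)\sim(2\pi t)^{-d}\sum t^j\Theta_j(x)$. We run the proof of the local index theorem [BGV, Ch. 4] with different weights.

Take normal coordinates $y$ at $x$ and trivialize the bundles by radial parallel transport. Endomorphisms are polynomials in the exterior multiplications $\varepsilon^j$ and contractions $\iota_j$ of $\wedge^{0,*}$, with coefficients in $\operatorname{End}G_x$. Give
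$$y,\quad\partial_y,\quad\iota_j,\quad\varepsilon^j,\quad\operatorname{End}G_x\qquad\text{the weights}\qquad-1,\quad1,\quad2,\quad0,\quad0.$$
In the associated graded algebra, the $\varepsilon^j$ and $\iota_j$ anticommute. Identify $\varepsilon^j$ with $d\bar z^j$ and $-\iota_j$ with $dz^j$, using a unitary frame.

Since $X$ is Kähler, curvature acts on $\wedge^{0,*}$ through products $\varepsilon\iota$. These have weight $2$, as in Getzler's filtration. So $\Box$ has weight $2$ and its usual leading part $\mathcal H+F_G(x)$. Here $\mathcal H$ is the harmonic oscillator for trivial coefficients, built from the entries of $R(x)$.

As $\bar\partial^*=-\sum\iota_j\nabla_j$, we have $\Delta-\Box=-\sum\iota_j(\nabla_jD)$. This has weight $2$ and leading part $\nabla D(x)$. Thus the leading part of $\Delta$ is $\mathcal H+\mathrm{At}_G(x)$.

The recursion for heat coefficients [BGV, §2.5] now shows that $\Theta_j$ has weight at most $2j$. It also shows that the leading parts of the $\Theta_j$ are the heat coefficients of $\mathcal H+\mathrm{At}_G(x)$. The entries of $R(x)$ are central, so by Mehler's formula these leading parts add up to $\mathrm{td}\cdot e^{-\mathrm{At}_G}$ at $y=0$.

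The supertrace on $\wedge^{0,*}$ kills every monomial that omits some $\varepsilon^j$ or $\iota_j$, and $\gamma$ has weight $0$. So $\operatorname{str}(\gamma\Theta_j)=0$ for $j<d$. Moreover, $\operatorname{str}(\gamma\Theta_d)$ is a universal multiple of the top component of $\mathrm{td}\wedge\operatorname{str}(\gamma e^{-\mathrm{At}_G})$. The classical case $D=0$, $\gamma=1$ of this pointwise identity fixes the constant. ∎

## 4. The Cardy constraint

Let $a=(E,D_E)$ and $b=(F,D_F)$. Take compactly supported cocycles representing $\alpha\in\mathrm{End}(a)$ and $\beta\in\mathrm{End}(b)$. We may assume $|\alpha|=|\beta|$, since otherwise both sides of (T3) vanish. Put
$$u_\alpha=\hat A^{1/2}\operatorname{str}(e^{-\mathrm{At}_E}\alpha),$$
and define $u_\beta$ likewise. For a $(p,q)$-form $u$, write $u^\vee=(-1)^pu$.

**The boundary side.** Apply Proposition 3.1 to $G=F\otimes E^*$ and $\gamma=\beta\otimes\alpha^*$. This operator sends $t$ to $(-1)^{|\alpha||t|}\beta t\alpha$. Since $\mathrm{At}_G=\mathrm{At}_F\otimes1-1\otimes\mathrm{At}_E^*$, we have
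$$\hat A\operatorname{str}(\gamma e^{-\mathrm{At}_G})=u_\beta\wedge u_\alpha^\vee.$$
Stokes' theorem lets us replace $\mathrm{td}$ by $\hat A$. So the right side of (T3) equals
$$(2\pi i)^{-d}\int_Xu_\alpha^\vee\wedge u_\beta.\tag3$$

**The bulk side.** The map $h\mapsto h\cdot\Omega$ identifies $\mathrm{PV}$ with $(\Omega^{*,*},\bar\partial-dW\wedge)$. Write $u\mapsto\hat u$ for its inverse. We have $\mathrm{tr}_a(e_a(h)\alpha)=\int\Omega\wedge\pi(h\cdot u_\alpha)$. Hence $f_a(\alpha)=(2\pi i)^{-d}\hat u_\alpha$, and
$$\mathrm{Tr}\big(f_a(\alpha)f_b(\beta)\big)=(2\pi i)^{-d}\int_X\Omega\wedge(\hat u_\alpha\cdot u_\beta).$$

Suppose $\hat u=\eta\,\psi_I$, with $\eta$ of degree $k$ and $|I|=l$. Each $\psi_i$ is an odd derivation whose image has no component of holomorphic degree $d$. Moving the $\psi_i$ across one at a time gives
$$\int\Omega\wedge(\hat u\cdot v)=(-1)^{dk+(d+1)l}\int u\wedge v=(-1)^{d|u|}\int u^\vee\wedge v.$$
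The second equality holds because $u$ has type $(d-l,k)$. So the left side of (T3) also equals (3). This proves (T3).

**Remark 4.1.** Let $X=\Sigma\times\mathbb C^2$ with $\Sigma$ a K3 surface, let $W=xy$, and let $a$ be the factorization $(x,y)$. Then $\mathrm{End}(a)=H^*(\Sigma,\mathcal O)$ has Euler characteristic $2$. Without $\hat A^{1/2}$, the form $u_1$ can be chosen to be pulled back from $\mathbb C^2$, so (3) vanishes. The Cardy constraint then fails for every normalization of the traces. Inserting an exponential of the Kähler form does not help, since it cancels in (3).

## 5. The maps $e_a$ are central algebra maps

Let $\mathcal C$ be the category of holomorphic factorizations of the functions $sW$, $s\in\mathbb Z$. Its morphisms are even twisted Dolbeault classes between objects with the same $s$. It is symmetric monoidal, with duals and symmetric powers.

Let $\mathfrak g=\Pi TX\oplus\mathcal Oc$ be the factorization of $0$ with odd local basis $\psi_i$, even generator $c$, and differential
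$$\psi_i\mapsto-(\partial_iW)c,\qquad c\mapsto0.$$
Setting $c=1$ identifies $\mathcal A(\operatorname{Sym}^N\mathfrak g)$ with $\mathrm{PV}$ for every $N\ge d$, compatibly with products.

For a factorization $E$ of $sW$, define $\rho:\mathfrak g\to\operatorname{End}E$ in holomorphic coordinates by
$$\rho(\psi_i)=\rho_i=[Q,\nabla_i],\qquad\rho(c)=s.$$
It is closed, since $[Q,\rho_i]=[sW,\nabla_i]=-s\,\partial_iW$. It obeys the Leibniz rule on tensor products, and $\sum dz^i\rho_i=-\mathrm{At}_E$. Taking $E=\mathfrak g$ defines a bracket on $\mathfrak g$.

**Lemma 5.1.** *In $\mathcal C$, the object $\mathfrak g$ is a Lie algebra, every object is a $\mathfrak g$-module, and every morphism is a module map.*

*Proof.* The element $c$ is central, and
$$[\psi_i,\psi_j]=Q(\Gamma_{ij}^k\psi_k)+(\partial_i\partial_jW)c.$$
This is symmetric in $i,j$ because $X$ is Kähler. So the bracket is super-antisymmetric.

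Consider the tensor $H_{ij}=[\nabla_i,\rho_j]-\Gamma^k_{ij}\rho_k$. Extend it to a map $\mathfrak g\otimes\mathfrak g\to\operatorname{End}E$ that vanishes when an argument is $c$. Then
$$[Q,H_{ij}]=[\rho_i,\rho_j]-s\,\partial_i\partial_jW-[Q,\Gamma^k_{ij}\rho_k]=[\rho_i,\rho_j]-\rho([\psi_i,\psi_j]).$$
So $H$ is a homotopy for the module identity. For $E=\mathfrak g$, that identity is the Jacobi identity.

Finally, a closed morphism $t$ satisfies $[\rho_i,t]=[Q,\nabla_it]$. So it commutes with $\rho$ up to the homotopy $\psi_i\mapsto\nabla_it$, $c\mapsto0$. ∎

We use Duflo's theorem in its tensor-categorical form (compare [Ko, §8.3]). Let $x$ be the tautological formal point of a dualizable Lie algebra $\mathfrak g$, and put
$$j(x)=\det\frac{\sinh(\operatorname{ad}x/2)}{\operatorname{ad}x/2},$$
where $\det=\exp\operatorname{tr}\log$ uses the categorical trace. Regard $\operatorname{Sym}\mathfrak g$ as the distributions supported at the origin.

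**Duflo's theorem.** *Let $E$ be a $\mathfrak g$-module in a $\mathbb C$-linear symmetric monoidal category with duals and symmetric powers. On invariant elements $h$ of $\operatorname{Sym}\mathfrak g$, the map $h\mapsto\langle h,j(x)^{1/2}e^{\rho(x)}\rangle$ is multiplicative.*

We recall why it holds in this generality. Put
$$Z_t=t^{-1}\log(e^{tx}e^{ty}),\qquad\Phi_t=\Big(\frac{j(tx)j(ty)}{j(tZ_t)}\Big)^{1/2}j(Z_t)^{1/2}e^{\rho(Z_t)}.$$
The assertion is that $\langle h\otimes h',\Phi_t\rangle$ takes the same value at $t=0$ and $t=1$. The Kashiwara–Vergne equations [KV] provide Lie series $F_t,G_t$ in $x,y$ with
$$\partial_t\Phi_t=\operatorname{tr}\big(\operatorname{ad}x\circ\partial_x(F_t\Phi_t)\big)+\operatorname{tr}\big(\operatorname{ad}y\circ\partial_y(G_t\Phi_t)\big).$$
The two terms are adjoint vector fields in $x$ and in $y$ applied to functions, so invariant distributions kill them. The equations have a solution as identities between Lie words and cyclic words [AM, AT]. They therefore hold in every such category.

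*Proof of (T2).* A class $h\in\mathrm{HPV}$ is a morphism to $\operatorname{Sym}^d\mathfrak g$ from the unit object or its parity shift. It is invariant by Lemma 5.1.

The tautological point is $x=\sum dz^i\psi_i+\eta c$, where $\eta$ is dual to $c$. On a brane, $\rho(x)=\eta-\mathrm{At}_E$, so $c=\partial/\partial\eta$ acts on $e^{\rho(x)}$ as $1$. The operator $\operatorname{ad}x$ is triangular, with diagonal blocks $-R$ on the odd summand and $0$ on $\mathcal Oc$. Hence $j(x)=\hat A$.

The Duflo map is therefore exactly (1), and $e_a$ is multiplicative. It is clearly unital. It supercommutes with morphisms because they are module maps. This completes the proof of Theorem A. ∎

## 6. An upper bound for homology

From now on, $(S,\mathfrak m)$ is a regular local ring or a graded polynomial ring, of dimension $d$. A *complex* is a finite free $\mathbb Z/2$-graded complex of $S$-modules. We write $h(Y)$ for the length of the total homology of $Y$.

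The arguments of [Wa, Va] rest on the inequality $h(Y\otimes Y)\le\operatorname{rk}Y\cdot h(Y)$. Its proof needs a finite filtration of $Y$ by free summands that the differential lowers. Periodic complexes need not have one, and the resulting bound $\operatorname{rk}Y\ge2^d$ fails for them. For example, in three variables the maps $v\mapsto x\times v$ and $v\mapsto(x\cdot v)x$ form a complex of rank $6$ with non-zero homology of finite length.

Our substitute is cruder, but its loss does not grow with the number of tensor factors. We recover the loss by taking high tensor powers.

**Lemma 6.1.** *Suppose that a system of parameters $f_1,\dots,f_d$ of colength $\mu$ acts null-homotopically on a complex $Y$. Then*
$$h(Y)\le2^{-d}\mu\operatorname{rk}Y.$$

*Proof.* The cone of a null-homotopic map splits. So the tensor product of $Y$ with the Koszul complex $K(f)$ is a sum of $2^d$ shifted copies of $Y$. It is also quasi-isomorphic to $Y/(f)Y$, which has length $\mu\operatorname{rk}Y$. ∎

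Let $E$ be a matrix factorization of $W$, with differential $D=A+B$ given by its two matrices. Then $[D,\partial_iD]=\partial_iW$ and $[D,A]=W$. So the ideal $(W,\partial W)$ acts null-homotopically on every tensor product having $E$ as a factor.

**Notation for Theorem B.** Put $d=n+2$, and let $W$ be the equation of $V$. By smoothness, $(W,\partial W)$ contains a system of parameters of degree $m$. So we may take $\mu=m^d$.

We may discard summands $\mathcal O(i)$ of $\mathcal M$, since this lowers the rank and preserves semistability. By [Ei], the module $M=\bigoplus_iH^0(\mathcal M(i))$ is then the cokernel of
$$A:\bigoplus S(-r_i)\to\bigoplus S(-g_i),$$
where $E=(A,B)$ is a factorization of $W$ with all entries in $\mathfrak m$. In particular, $E$ is not contractible. Since $\det A$ is a constant multiple of $W^a$,
$$\operatorname{rk}E\le2am.\tag4$$

## 7. Positive characteristic

VandeBogert [Va] proved the next inequality for $p=2$ and differential modules with a free flag. We adapt his argument to all primes and all periodic complexes.

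**Proposition 7.1.** *Let $S$ be regular local of characteristic $p$, and let $h(Y)<\infty$. Then $h(Y^{\otimes p})\ge p^dh(Y)$.*

*Proof.* Let $Z$ be a complex with an automorphism $\sigma$ satisfying $\sigma^p=1$, and let $u\in S$. Define $T_u(Z)=(Se_0\oplus Se_1)\otimes Z$, where $e_i$ has parity $i$. Its differential is that of $Z$ plus the map
$$e_0z\mapsto u\,e_1(1-\sigma)z,\qquad e_1z\mapsto u\,e_0(1-\sigma)^{p-1}z.$$
Suppose first that $u$ is a unit. Put $\mathcal T(Y)=H^0(T_u(Y^{\otimes p}))$, with $\sigma$ the cyclic permutation.

*The functor $\mathcal T$ is homological.* The complex $T_u(S[\mathbb Z/p])$ is split exact, so $T_u$ of an induced complex is contractible. An exact sequence $0\to Y'\to Y\to Y''\to0$ gives a $\sigma$-stable filtration of $Y^{\otimes p}$. Its extreme quotients are $Y'^{\otimes p}$ and $Y''^{\otimes p}$, and all the others are induced. So $\mathcal T(Y')\to\mathcal T(Y)\to\mathcal T(Y'')$ is exact. In particular, $\mathcal T$ is additive.

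If $Y=(S\xrightarrow{1}S)$, then $Y^{\otimes p}$ comes from a bounded acyclic $\mathbb Z$-graded complex. Its canonical truncations filter it equivariantly by cones of isomorphisms, so $\mathcal T(Y)=0$. Every contractible complex is a sum of shifts of this $Y$. Hence $\mathcal T$ descends to a homological functor on the homotopy category.

*Computation of $\mathcal T$.* Both $\mathcal T(S)$ and $\mathcal T(\Pi S)$ are free of rank one. On them, $\mathcal T$ sends multiplication by $s$ to multiplication by $s^p$. A homogeneous homology class of $Y$ is a homotopy class of maps from $S$ or $\Pi S$. We therefore obtain a natural map
$$\mathrm{Fr}^*H(Y)\to\mathcal T(Y),$$
which is bijective for $Y=S$ and $Y=\Pi S$. Frobenius is flat by Kunz's theorem, so both sides are homological functors.

The objects $S$ and $\Pi S$ generate the homotopy category under cones. To see this, map a free module onto $H(Y)$ minimally and take the cone. This replaces $H(Y)$ by its syzygy module. After at most $d+1$ steps we reach an acyclic complex. Its cycles are $d$-th syzygies, hence free, so it is contractible.

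The natural map is thus always bijective, and $\mathcal T(Y)$ has length $p^dh(Y)$.

*Specialization.* Now let $u$ be an indeterminate. Put $S'=S[u]_{(\mathfrak m,u)}$, $\mathfrak p=\mathfrak mS'$ and $L=H^0(T_u(Y^{\otimes p}\otimes S'))$. The computation above, applied over $S'_{\mathfrak p}$, gives $\operatorname{length}L_{\mathfrak p}=p^dh(Y)$.

On the other hand, $L/uL$ embeds in $H^0(T_0(Y^{\otimes p}))\cong H(Y^{\otimes p})$. This has finite length, because $Y$ is locally contractible off the closed point. So $\dim L\le1$, and the associativity formula for multiplicities gives
$$h(Y^{\otimes p})\ge\operatorname{length}(L/uL)\ge e(u;L)\ge\operatorname{length}L_{\mathfrak p}.\qquad∎$$

*Proof of Theorems C(1) and B(1).* Let $Y=\operatorname{End}E$. It has $h(Y)\ge1$, since the identity is not a boundary. For every power $q$ of $p$, Proposition 7.1 and Lemma 6.1 give
$$q^d\le h(Y^{\otimes q})\le(\nu/2)^d(\operatorname{rk}E)^{2q}.$$
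Choose $q$ with $3\nu\le2q<3p\nu$. Then $(\operatorname{rk}E)^{3p\nu}\ge3^d$, which proves C(1). For B(1), complete at $\mathfrak m$, take $\nu=m$, and use (4). ∎

## 8. Characteristic zero

Over $\mathbb C$ we bound homology from below by the trace of a cyclic permutation, as in [Wa, BMTW].

*Proof of Theorem C(2).* Let $Y=\operatorname{Hom}(E,F)$. By Künneth, its $q$-th external power over the power series ring in $qd$ variables has homology $H(Y)^{\otimes q}$. The cyclic permutation $\sigma$ has supertrace $\chi(E,F)$ on this space.

Tensoring with the Koszul complex of the diagonal gives a complex equivariantly quasi-isomorphic to $Y^{\otimes q}$. The equations of the diagonal span $d$ copies of the reduced permutation representation, on each of which $\det(1-\sigma)=q$. Filtering by Koszul degree gives
$$\operatorname{str}(\sigma\mid H(Y^{\otimes q}))=q^d\chi(E,F).$$
By Lemma 6.1, $q^d\le(\nu/2)^d(\operatorname{rk}Y)^q$. Now take $q=\lceil3\nu/2\rceil\le3\nu$. ∎

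In the graded case we combine the permutation with a rotation. Put
$$P_E(t)=\sum t^{g_i}-\sum t^{r_i},\qquad\zeta=e^{2\pi i/m}.$$
The Hilbert series of $M$ is $P_E(t)/(1-t)^d$.

**Proposition 8.1.** *For every $j\ge1$,*
$$(\operatorname{rk}E)^{9j}\ge|P_E(\zeta^j)|\,(9/\pi)^d.$$

*Proof.* Put $q=9j$, $z=e^{2\pi i/9m}$ and $\omega=z^m$. Let $E_s=(A,sB)$, which factorizes $sW$. Since $\sum_{i=0}^{q-1}\omega^i=0$, the tensor product
$$Y=E_1\otimes E_\omega\otimes\dots\otimes E_{\omega^{q-1}}$$
is a complex.

The maps $A$ and $B$ have degrees $0$ and $m$. So the operator $z^{\deg}$ carries $E_s$ to $E_{\omega s}$. Apply it to $Y$ and then move the last factor to the front. This defines a $\mathbb C$-linear automorphism $\tau$ of the complex $Y$. It has finite order and satisfies $\tau x_i=zx_i\tau$.

The quasi-isomorphism $Y\otimes K(x_1,\dots,x_d)\to Y/\mathfrak mY$ gives
$$(1-z)^d\operatorname{str}(\tau\mid H(Y))=\operatorname{str}\big(\tau\mid(E/\mathfrak mE)^{\otimes q}\big)=P_E(z^q)=P_E(\zeta^j).$$
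Since $|1-z|\le2\pi/9m$, Lemma 6.1 yields
$$|P_E(\zeta^j)|\Big(\frac{9m}{2\pi}\Big)^d\le h(Y)\le\Big(\frac m2\Big)^d(\operatorname{rk}E)^q.\qquad∎$$

**Lemma 8.2.** *If $\mathcal M$ is semistable and non-split, then $1-t^m$ does not divide $P_E$.*

*Proof.* Put $g=\min g_i$ and $r=\max r_i$. A generator of degree $g$ gives a non-zero map $\mathcal O(-g)\to\mathcal M$.

No row of $B$ is divisible by $W$, because $BA=W$ and the entries of $A$ lie in $\mathfrak m$. So a row of $B$ gives a non-zero map $\mathcal M\to\mathcal O(m-r)$. Normalize slopes so that $\mathcal O(1)$ has slope $1$. Semistability gives
$$-g\le\operatorname{slope}\mathcal M\le m-r.$$
All exponents of $P_E$ therefore lie in $[g,r]\subset[g,g+m]$. Every relation has degree greater than $g$, so the coefficient $b$ of $t^g$ is the number of generators of degree $g$.

Suppose that $1-t^m$ divides $P_E$. Then $P_E=bt^g(1-t^m)$. Hence $r=g+m$, and $\mathcal M(g)$ has slope $0$. The generators of degree $g$ give a map $\mathcal O^b\to\mathcal M(g)$ that is injective on global sections. Its image is torsion-free, globally generated and of degree at most $0$, hence trivial. So the map is injective.

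Thus $(S/W)(-g)^b$ embeds in $M$. The two modules have the same Hilbert series, so they are equal. Then $\mathcal M$ splits, a contradiction. ∎

*Proof of Theorem B(2).* By Lemma 8.2, $P_E$ reduces modulo $t^m-1$ to a non-zero integer vector. Parseval's identity gives $|P_E(\zeta^j)|\ge1$ for some $j$. Since $P_E(1)=0$, we may take $1\le j\le m/2$ after complex conjugation. As $9/\pi>e$, Proposition 8.1 gives $\operatorname{rk}E\ge e^{2d/9m}$. Now use (4). ∎

## 9. Ulrich bundles

Let $\mathcal M$ be Ulrich, generated in degree $0$. Then $P_E=am(1-t)$, so $|P_E(\zeta)|\ge4a$. Proposition 8.1 gives $2am\ge e^{d/9}$, which implies B(3) when $m\le n$.

Assume from now on that $m\ge n$. We need an upper bound in terms of the rank $a$ rather than the number of generators $am$. Put
$$q=24,\qquad k_0=\lceil(n+1)m/2\rceil,\qquad K=k_0+2qm,\qquad\Lambda=\binom{K+n}{n}.$$
Let $k$ range over the integers with $k_0\le k<k_0+qm$. Write $\Psi^q$ for the Adams operation, and put $c_k=\chi\big((\Psi^q\mathcal M)(k)\big)$.

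**Upper bound.** The periodic resolution of $\mathcal M$ has terms $\mathcal O(-im)^{am}$ in position $2i$ and $\mathcal O(-im-1)^{am}$ in position $2i+1$. Its $q$-th tensor power resolves $\mathcal M^{\otimes q}$. The $j$-th term of that resolution is a sum of bundles $\mathcal O(-b)$ with $b\le jm/2$.

For $j\le n-1$ we have $k-b\ge m$, so $\mathcal O(k-b)$ has no higher cohomology on $V$. By dimension shifting, neither does $\mathcal M^{\otimes q}(k)$.

The matrix $B$ embeds $\mathcal M$ in $\mathcal O(m-1)^{am}$. Taking tensor powers and projecting to suitable summands embeds $\mathcal M^{\otimes q}(k)$ in $\mathcal O(K)^{a^q}$. The class $\Psi^q\mathcal M$ is the alternating sum of the hook Schur powers of $\mathcal M$, whose direct sum is a summand of $\mathcal M^{\otimes q}$. Therefore
$$|c_k|\le h^0(\mathcal M^{\otimes q}(k))\le a^qm\Lambda.\tag5$$

**Lower bound.** Let $f(t)$ be a rational function regular at $t=1$. Evaluating it at $[\mathcal O(-1)]$ gives a class in $K(V)\otimes\mathbb C$ with Hilbert polynomial
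$$-\operatorname{Res}_{t=1}\ t^{-k-1}f(t)\frac{1-t^m}{(1-t)^d}\,dt.$$
For $f(t)=am(1-t)/(1-t^m)$, this is the Hilbert polynomial of $\mathcal M$.

The Todd class of $V$ is an invertible polynomial in the hyperplane class $H$. So the Hilbert polynomial of a class determines, and is determined by, the numbers $\int\mathrm{ch}_iH^{n-i}$. It follows that $\Psi^q\mathcal M$ has the same Hilbert polynomial as $f(t^q)$.

Set
$$\Phi(t)=\frac{am(1-t^q)(1-t^m)}{(1-t^{qm})(1-t)^{n+2}}=\sum_k\Phi_kt^k.$$
The residue theorem gives
$$\Phi_k-c_k=\sum_{z^{qm}=1,\ z\ne1}b_zz^{-k},\qquad b_z=\frac aq\cdot\frac{(1-z^q)(1-z^m)}{(1-z)^{n+2}}.$$
Our range of $k$ is a full period, so $|b_z|\le\max_k|\Phi_k-c_k|$ for each $z$.

The series $(1+\dots+t^{q-1})(1+\dots+t^{m-1})/(1-t^{qm})$ has coefficients between $0$ and $q$. Hence $0\le\Phi_k\le amq\Lambda$.

For $z=e^{2\pi i/qm}$ we have $|1-z^q|\ge|1-z|$, $|1-z^m|\ge4/q$ and $|1-z|\le2\pi/qm$. Combining these estimates with (5),
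$$\frac{2am}{\pi q}\Big(\frac{qm}{2\pi}\Big)^n\le|b_z|\le(q+1)a^qm\Lambda.$$

**Conclusion.** Since $m\ge n$, we have $K+n\le m(n/2+2q+2)$. Thus
$$\Lambda\le\Big(\frac{e(K+n)}n\Big)^n\le\Big(\frac{em}2\Big)^ne^{4q+4}.$$
With $q=24$, this gives
$$a^{23}\ge\frac{2e^{-100}}{600\pi}\Big(\frac{24}{\pi e}\Big)^n\ge e^{n-107}.$$
Since $e^{107/23}<105$, Theorem B(3) follows. ∎
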